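\documentclass{article}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Bound states of Schr\"odinger operators periodic in some directions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the operator
\[
\cH=-\Delta+V_0(x_1,x_2)+U(x_1,x_2)
\]
in $L_2(\R^2)$, where $V_0$ is periodic in both variables and the line defect $U$ is periodic in $x_1$ and decays exponentially in $x_2$. For any prescribed rate of decay we construct smooth real $V_0$ and $U$ such that $\cH$ has an isolated eigenvalue of infinite multiplicity in a gap of $-\Delta+V_0$. Thus periodicity in one direction does not force the spectrum to be absolutely continuous, even for a smooth bounded potential. The result is carried over to the acoustic operator and to higher dimensions. We also show that each excited Landau level survives as an eigenvalue for some non-constant magnetic field depending on one variable. This disproves the conjecture on absolute continuity in the Iwatsuka model.
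\end{abstract}

\section{Introduction}

\subsection{The spectrum of periodic operators}

A Schr\"odinger operator whose potential is bounded and periodic in all directions has purely absolutely continuous spectrum. This is a theorem of Thomas \cite{T}; its extensions are surveyed in \cite{K}.

We recall why there are no eigenvalues. The Floquet--Bloch decomposition replaces the operator by a family $\cH(\mathbf k)$ on the period cell. This family is analytic in the quasimomentum $\mathbf k$ and has compact resolvent. An eigenvalue $\lambda$ of the original operator would be an eigenvalue of $\cH(\mathbf k)$ for all real $\mathbf k$ (a \emph{flat band}), and then for all complex $\mathbf k$. But $\cH(\mathbf k)-\lambda$ is invertible for suitable $\mathbf k$ with large imaginary part.

\subsection{Operators periodic in only some directions}

In a waveguide the coefficients are periodic only along the guide. One still expects guided waves to travel, so that there are no bound states. If the cross-section is bounded, the fibers have compact resolvent, and this expectation has been confirmed in many cases; see \cite{SW,K}. For a ``soft'' waveguide the cell is unbounded. The fibers then have essential spectrum, which may block the continuation in $\mathbf k$. The problem is \emph{whether periodicity in one direction nevertheless excludes eigenvalues}. It has been studied in two settings.

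\emph{Electric potentials.} Filonov and Klopp \cite{FK} proved absolute continuity for potentials that are periodic in some variables and decay superexponentially in the others. Filonov \cite{F} proved the absence of eigenvalues when the decay is faster than a power with exponent greater than one. For a line defect in a periodic medium, the question of bound states arises in the work of Kuchment and Ong \cite{KO}. Hoang and Radosz \cite{HR} showed that there are none for the Helmholtz operator in the plane if the defect is confined to a strip. All these results restrict the behavior of the medium far from the guide. To our knowledge it was not known whether such restrictions are needed, and no bounded potential periodic in one direction was known to have a bound state.

\emph{Magnetic fields.} A constant field in the plane produces the Landau levels, which are flat bands. Iwatsuka \cite{I} considered fields that depend on one variable and lie between two positive constants, and gave sufficient conditions for absolute continuity. Further conditions were found in \cite{MP,EK,Tu}. It is conjectured that the spectrum is absolutely continuous whenever such a field is not constant; see \cite[\S 6.5]{CFKS} and \cite{EK}.

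\subsection{Main goal and main results}

We show that the answer is negative in both settings. Theorem \ref{th1}, the main result, gives a smooth periodic medium in the plane and a smooth, exponentially decaying line defect whose guided band is exactly flat. Theorem \ref{th2} gives counterexamples to the magnetic conjecture at every excited Landau level. The defect in Theorem \ref{th1} is not confined to a strip, and we do not settle the question for defects of bounded cross-section in dimension $d\ge3$.

The proof of Theorem \ref{th1} works near a spectral threshold, as does the method used by Bunoiu, Cardone and Suslina \cite{BCS} to extend the spectral approach to homogenization \cite{BS} to unbounded cells. They decompose the operator in the periodic direction only and analyze the fibers layer by layer. Near the threshold, the resolvent is then approximated by the resolvent of a one-dimensional operator, multiplied by the infinite-rank projection onto the lowest mode of the layer.

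We obtain a similar approximation, at complex quasimomentum, for a square net of potential wells (``wires''). There are now two one-dimensional operators, one for the horizontal wires and one for the vertical wires. Just below their common threshold they govern the long-range behavior of the resolvent (Proposition \ref{pr-res}).

A row of impurities at the crossings $(j,-j)$ binds a narrow band. Its width is due to tunnelling from $(0,0)$ to the points $(j,-j)$. A weak scatterer at the crossing $(j,0)$ opens a second route between these points: out along a horizontal wire and back along a vertical one. This route is much more efficient than direct tunnelling, so an exponentially weak scatterer can cancel the tunnelling amplitude. Destructive interference is the familiar source of flat bands in lattice models. In the continuum infinitely many amplitudes must be cancelled at once, and we do this by a contraction argument in a Wiener algebra.

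The proof of Theorem \ref{th2} is short and independent. It uses chains of Laplace transformations, whose role in producing infinitely degenerate levels is due to Novikov and Veselov \cite{NV}. Our contribution there is to start the chain at a purely magnetic operator and to solve the resulting equations near a constant field. The closest result we know is that of Danilov \cite{D}, who found periodic \emph{electric} potentials that preserve a Landau level of a constant field.

\subsection{Plan of exposition}

Section \ref{s2} states the theorems and defines the operators. In Section \ref{s3}, Theorem \ref{th1} is reduced to a statement about operators in a strip, and then to Proposition \ref{pr-main} on an infinite linear system. Sections \ref{s4} and \ref{s5} give the approximation of the background resolvent. Proposition \ref{pr-main} is proved in Sections \ref{s6} and \ref{s7}. The acoustic operator is treated in Section \ref{s8}, the magnetic operator in Section \ref{s9}, and higher dimensions in Section \ref{s10}.

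\subsection{Notation}

The construction has one large parameter $L$. Constants $C$, including those implied by $O(\cdot)$, do not depend on $L$ or on any index. The symbol $o(1)$ denotes a number, vector or operator whose norm tends to zero as $L\to\infty$, uniformly in all other variables. Statements involving $L$ are made for $L$ sufficiently large.

We write $\langle f,g\rangle=\int fg$, without complex conjugation, and $T^\top$ for the transpose with respect to this pairing. We put $\cA(s)=\{\zeta\in\mathbb C\setminus\{0\}:|\log|\zeta||\le s\}$. A function is called analytic in $\cA(s)$ if it is analytic in a neighborhood of this set. Standard facts on direct integrals and on Hill's equation can be found in \cite[\S XIII.16]{RS}.

\section{Definition of the operators. Main results}\label{s2}

\subsection{Main results}

\begin{theorem}\label{th1}
For every $\nu>0$ there exist real functions $V_0,U\in C^\infty(\R^2)$ and a number $\lambda_*\in\R$ with the following properties.

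$1^\circ$. The function $V_0$ is $\Z^2$-periodic. The function $U$ is $1$-periodic in $x_1$, and $|\partial^\alpha U(\bx)|\le C_\alpha e^{-\nu|x_2|}$ for every multi-index $\alpha$.

$2^\circ$. The point $\lambda_*$ lies in an inner gap of the spectrum of $\cH_0=-\Delta+V_0$, and $\sup U<\lambda_*-\inf\spec\cH_0$.

$3^\circ$. The point $\lambda_*$ is isolated in the spectrum of $\cH=\cH_0+U$ and is an eigenvalue of infinite multiplicity. It has an eigenfunction $\psi$ with $e^{\delta|\bx|}\psi\in L_2(\R^2)$ for some $\delta>0$.
\end{theorem}

For a smooth function $B$ on $\R$ with a primitive $A$, put
\[
\cH_B=(-i\partial_1-A(x_2))^2-\partial_2^2\quad\text{in }L_2(\R^2).
\]

\begin{theorem}\label{th2}
Let $b>0$, $\delta>0$, and let $n\ge1$ be an integer. There exists a non-constant real-analytic periodic function $B$ with $|B-b|<\delta$ such that $(2n+1)b$ is an eigenvalue of $\cH_B$ of infinite multiplicity.
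\end{theorem}

\subsection{One wire and one crossing}

Fix an even real $w\in C_0^\infty(\R)$ such that $h_*=-d^2/ds^2+w(s)$ has exactly one negative eigenvalue, equal to $-1$. (A weak well has one negative eigenvalue, and a dilation moves it to $-1$.) Let $\varphi>0$ be the normalized eigenfunction, and let $\operatorname{supp}w\subset(-r,r)$.

We use the Combes--Thomas estimate \cite{CT} in the following form. There is $\theta_0\in(0,1/4]$, depending only on $w$, such that
\begin{equation}\label{CT}
\|e^{\theta s}(\widetilde h-E)^{-1}e^{-\theta s}\|\le C(1+|E|)^{-1},\qquad -\theta_0\le\theta\le\theta_0,
\end{equation}
whenever $\widetilde h=-d^2/ds^2+\widetilde w$ with real $\widetilde w$, $|\widetilde w|\le\max|w|$, and
\[
-2\le\re E\le0,\qquad \operatorname{dist}(E,\spec\widetilde h)\ge1/4 .
\]
Indeed, the conjugation adds $2\theta\,d/ds-\theta^2$ to $\widetilde h$, and $(d/ds)(\widetilde h-E)^{-1}$ is uniformly bounded. We fix
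\[
\mu=\theta_0/100,\qquad \lambda=-1-\mu^2 .
\]

For $\kappa\ne0$ let $f_+(s,\kappa)$ be the solution of $h_*f=-\kappa^2f$ that equals $e^{-\kappa s}$ for $s\ge r$. Put $f_-(s,\kappa)=f_+(-s,\kappa)$. Then
\[
f_+(s,\kappa)=a(\kappa)e^{-\kappa s}+b(\kappa)e^{\kappa s},\qquad s\le-r,
\]
with $a$ and $b$ analytic. The Wronskian of $f_+$ and $f_-$ is $2\kappa a(\kappa)$. The only zero of $a$ in the half-plane $\re\kappa>0$ is the simple zero $\kappa=1$.

The operator $H_*=h_*\otimes I+I\otimes h_*$ in $L_2(\R^2)$ describes two crossing wires. We denote its variables by $\by=(y_1,y_2)$. Its spectrum is $\{-2\}\cup[-1,\infty)$ and does not contain $\lambda$.

\begin{lemma}\label{l-bump}
There exist an open disc $\mathcal B\subset(-r,r)^2$ centered at the origin and a radial function $\vartheta\in C_0^\infty(\R^2)$, positive in $\mathcal B$ and zero outside, with the following properties. The functions $f_\pm(y_1,\mu)$ do not vanish in $\mathcal B$. The compact operator
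\[
K_*=\vartheta(H_*-\lambda)^{-1}\vartheta\quad\text{in }\mathfrak H=L_2(\mathcal B)
\]
has the simple eigenvalue $1$, with a positive normalized eigenfunction $\chi$.
\end{lemma}

\textbf{Proof.} We have $f_+(0,\mu)=f_-(0,\mu)\ne0$, since the Wronskian is nonzero. This gives the first property for a small disc.

The operators $(H_*-\lambda)^{-1}$ and $(-\Delta+1)^{-1}$ map $L_1$ to $L_2$ and $L_2$ to $L_\infty$. By the resolvent identity their difference has a bounded kernel. The kernel of $(-\Delta+1)^{-1}$ tends to $+\infty$ on the diagonal. Hence the kernel of $(H_*-\lambda)^{-1}$ is positive on $\mathcal B\times\mathcal B$ if $\mathcal B$ is small. By the Perron--Frobenius theorem, $\|K_*\|$ is then a simple eigenvalue with a positive eigenfunction. We multiply $\vartheta$ by a constant to make $\|K_*\|=1$. $\blacksquare$

\medskip
Let $J$ be the operator that interchanges $y_1$ and $y_2$. It commutes with $K_*$, so $J\chi=\chi$.

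\subsection{The periodic medium and the defect}

For $L>4r$ we put $\gamma=\theta_0L$ and
\[
h=-\frac{d^2}{ds^2}+\sum_{n\in\Z}w(s-nL),\qquad H_0=h\otimes I+I\otimes h .
\]
By Lemma \ref{l-band} below, the spectrum of $h$ below $-\mu^2/4$ is a single band, which shrinks to $-1$ as $L\to\infty$. Therefore $\inf\spec H_0=-2+o(1)$, and $\lambda$ lies in an inner gap of $H_0$. We write $R=(H_0-\lambda)^{-1}$.

Fix $\varrho\ge1$. Let $\mathfrak T$ be the Banach space of real sequences $t=(t_j)_{j\ge0}$ with the norm
\[
\|t\|=\sum_{j\ge0}|t_j|\varrho^{2j}.
\]
For $t\in\mathfrak T$ put $q_0=1+t_0$ and $q_j=t_j$ for $j\ge1$, and define
\begin{equation}\label{defH}
U_t(\by)=-\sum_{\bn\in\Z^2:\ n_1+n_2\ge0}q_{n_1+n_2}\,\vartheta^2(\by-L\bn),\qquad H=H_0+U_t .
\end{equation}
The operator $H$ commutes with the translation by $(L,-L)$.

\section{Reduction to operators in a strip}\label{s3}

\subsection{Direct integral decomposition}

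Let $\Omega=\{\by:-L/2<y_1-y_2<3L/2\}$. For $k\in\R$ let $H(k)$ and $H_0(k)$ be the realizations of $H$ and $H_0$ in $L_2(\Omega)$ with the quasiperiodicity condition
\[
\Psi(y_1+L,y_2-L)=e^{-2ik}\Psi(y_1,y_2).
\]
The operator $H$ is unitarily equivalent to the direct integral of $H(k)$ over $k\in[0,\pi)$.

\begin{theorem}\label{th-fib}
Let $\varrho\ge1$. For every sufficiently large $L$ there exists $t\in\mathfrak T$, with $\|t\|=o(1)$, such that $\lambda$ is a simple eigenvalue of $H(k)$ for every $k\in\R$.
\end{theorem}

\textbf{Deduction of Theorem \ref{th1}.} Take $\varrho=e^\nu$. The potential $U_t$ tends to zero at infinity in $\Omega$, so the spectrum of $H(k)$ in the gap of $H_0$ is discrete. After a gauge transformation, the resolvent of $H(k)$ is norm continuous in $k$. Hence for $k$ near any given $k_0$, the spectrum of $H(k)$ in some fixed neighborhood of $\lambda$ consists of one simple eigenvalue. By Theorem \ref{th-fib} this eigenvalue is $\lambda$. By compactness, $\lambda$ is an isolated point of $\spec H$.

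The spectral projection of $H$ for $\{\lambda\}$ is a direct integral of projections of rank one, so its rank is infinite. It is also a contour integral of the resolvent. By the Combes--Thomas estimate it therefore maps compactly supported functions to exponentially decaying ones, and not all of these images are zero.

Now put $x_1=(y_1-y_2)/(2L)$ and $x_2=(y_1+y_2)/(2L)$. Then $\Delta_\bx=2L^2\Delta_\by$, and we take
\[
\cH_0=2L^2H_0,\qquad U=2L^2U_t,\qquad \lambda_*=2L^2\lambda .
\]
Unit shifts of $x_1$ and $x_2$ are the translations of $\by$ by $(L,-L)$ and $(L,L)$. On the support of a term of (\ref{defH}) with $n_1+n_2=j$ we have $|x_2-j/2|\le1/4$, while $|q_j|\le2e^{-2\nu j}$. This gives $1^\circ$. Finally, $\sup U_t\le\|t\|\max\vartheta^2=o(1)$ and $\lambda-\inf\spec H_0=1-\mu^2+o(1)$, which gives $2^\circ$. $\blacksquare$

\subsection{Reduction to a linear system}

For a bounded operator $T$ in $L_2(\R)$ and $n\in\Z$, let $T[n]$ be the operator $f\mapsto(Tf)(\cdot+nL)$ in $L_2(-r,r)$; here $f$ is extended by zero. For $T$ in $L_2(\R^2)$ and $\bn\in\Z^2$ we define $T[\bn]$ in $L_2((-r,r)^2)$ in the same way. We introduce the operators in $\mathfrak H$
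\begin{equation}\label{defK}
\hK(j;\sigma)=\sum_{n_1+n_2=j}\sigma^{n_1-n_2}\,\vartheta R[\bn]\vartheta,\qquad j\in\Z .
\end{equation}
Since $\lambda\notin\spec H_0$, the norms $\|R[\bn]\|$ decay exponentially, and the series converges for $|\sigma|=1$. The kernel of $R$ is real and symmetric. Therefore, wherever the series converge,
\begin{equation}\label{sym}
\hK(j;\sigma)^\top=\hK(-j;1/\sigma),\qquad \hK(j;-\sigma)=(-1)^j\hK(j;\sigma),\qquad \overline{\hK(j;\sigma)}=\hK(j;\bar\sigma).
\end{equation}
The bar over an operator denotes conjugation of its kernel.

Let $\mathfrak X$ be the space of sequences $u=(u_j)_{j\ge0}$ in $\mathfrak H$ with finite norm $\sup_j\varrho^{-j}\|u_j\|$. Consider the system
\begin{equation}\label{sys}
u_j=\sum_{l\ge0}\hK(j-l;\sigma)\,q_lu_l,\qquad j\ge0,\qquad u\in\mathfrak X .
\end{equation}

\begin{lemma}\label{l-BS}
For $\sigma=e^{ik}$, $k\in\R$, the space of solutions of \textup{(\ref{sys})} is isomorphic to $\operatorname{Ker}(H(k)-\lambda)$.
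\end{lemma}

\textbf{Proof.} The operator $(H_0(k)-\lambda)^{-1}$ acts on quasiperiodic functions by the kernel of $R$. Let $\Psi\in\operatorname{Ker}(H(k)-\lambda)$, so that $\Psi=-RU_t\Psi$. For $n_1+n_2=j$ put
\begin{equation}\label{uPsi}
u_j=\sigma^{n_1-n_2}\,\vartheta\,\Psi(\cdot+L\bn).
\end{equation}
By quasiperiodicity this depends only on $j$. The sequence $u$ is bounded, and the equation $\Psi=-RU_t\Psi$ gives (\ref{sys}). If $u=0$, then $U_t\Psi=0$ and so $\Psi=0$.

Conversely, let $u$ solve (\ref{sys}). Then $\sum_l\|q_lu_l\|<\infty$, so the quasiperiodic function
\[
f=\sum_{n_1+n_2\ge0}\sigma^{n_2-n_1}q_{n_1+n_2}(\vartheta u_{n_1+n_2})(\cdot-L\bn)
\]
belongs to $L_2(\Omega)$. By (\ref{sys}), the function $\Psi=(H_0(k)-\lambda)^{-1}f$ satisfies (\ref{uPsi}). Hence $f=-U_t\Psi$, that is, $H(k)\Psi=\lambda\Psi$. $\blacksquare$

\medskip
Thus Theorem \ref{th-fib} follows from the next statement.

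\begin{proposition}\label{pr-main}
For every sufficiently large $L$ there exists $t\in\mathfrak T$, with $\|t\|=o(1)$, such that the space of solutions of \textup{(\ref{sys})} is one-dimensional whenever $|\sigma|=1$.
\end{proposition}

\section{The one-dimensional operator $h$}\label{s4}

\subsection{The resolvent}

We write $g(n;E)=(h-E)^{-1}[n]$ and $g_*(E)=(h_*-E)^{-1}[0]$. Let $\alpha_*(\kappa)$ be the operator in $L_2(-r,r)$ with the kernel $f_+(s,\kappa)f_-(s',\kappa)/(2\kappa a(\kappa))$.

\begin{lemma}\label{l-res}
Let $\kappa$ range over a fixed compact subset of $\{\re\kappa>0,\ \kappa\ne1\}$, and let $E=-\kappa^2$. Then $E\notin\spec h$ and
\[
g(0;E)=g_*(E)+o(1),\qquad g(n;E)=g(-n;E)^\top=z^n\alpha\quad(n\ge1).
\]
Here
\[
z=a(\kappa)^{-1}e^{-\kappa L}(1+o(1)),\qquad \alpha=\alpha_*(\kappa)+o(1).
\]
The number $z$ and the operator $\alpha$ are analytic in $\kappa$, and $z(\bar\kappa)=\overline{z(\kappa)}$.
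\end{lemma}

\textbf{Proof.} We look for a solution of $h\psi=E\psi$ with $\psi(s+L)=z\psi(s)$ and $\psi=f_++\epsilon f_-$ on $(r-L,L-r)$. On $(r,L-r)$ we compare the coefficients of $e^{-\kappa s}$ and $e^{\kappa s}$ in $\psi(s)$ and $z\psi(s-L)$. This gives
\[
1+\epsilon b=zae^{\kappa L},\qquad \epsilon a=z(b+\epsilon)e^{-\kappa L}.
\]
Eliminating $z$, we get $\epsilon=a^{-2}e^{-2\kappa L}(1+\epsilon b)(b+\epsilon)$. By contraction this equation has a unique solution with $|\epsilon|\le1$. It is analytic in $\kappa$, and $\epsilon=o(1)$. The formula for $z$ follows, and $|z|<1$.

The solutions $\psi(s)$ and $\psi(-s)$ decay at $+\infty$ and $-\infty$ respectively. Their Wronskian is $2\kappa a(1-\epsilon^2)\ne0$. So the kernel of $(h-E)^{-1}$ is symmetric and equals $\psi(s)\psi(-s')/(2\kappa a(1-\epsilon^2))$ for $s>s'$. All the assertions follow from this formula. $\blacksquare$

\subsection{The lowest band}

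Let $p_*$ be the operator in $L_2(-r,r)$ with the kernel $\varphi(s)\varphi(s')$.

\begin{lemma}\label{l-band}
There is a function $E(\eta)$, analytic in $\cA(\gamma/2)$, with
\[
E(\eta)=-1+O(e^{-L/3}),\qquad E(\bar\eta)=\overline{E(\eta)},
\]
and with the following property. For $|\eta|=1$, the number $E(\eta)$ is a simple eigenvalue of $h$ under the condition $u(s+L)=\eta u(s)$, and it is the only eigenvalue below $-\mu^2/4$.

Let $P$ be the spectral projection of $h$ for this band. Then the function $p(\eta)=\sum_nP[n]\eta^{-n}$ is analytic in $\cA(\gamma/2)$ and equals $p_*+o(1)$ there.
\end{lemma}

\textbf{Proof.} In the basis $e^{\mp\kappa s}$, the transfer matrix across one well has the diagonal entries $a(\kappa)$ and $a(-\kappa)$. So the trace of the monodromy matrix at $E=-\kappa^2$ is $a(\kappa)e^{\kappa L}+a(-\kappa)e^{-\kappa L}$. The eigenvalues with multiplier $\eta$ are therefore given by
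\[
a(\kappa)=e^{-\kappa L}(\eta+\eta^{-1})-e^{-2\kappa L}a(-\kappa).
\]
For $|\kappa-1|\le1/8$ and $\eta\in\cA(L/2)$ the right-hand side is $O(e^{-3L/8})$. By Rouch\'e's theorem there is exactly one root $\kappa(\eta)$ in this disc. It is simple and analytic in $\eta$, and $\kappa(\eta)=1+O(e^{-3L/8})$. For $|\eta|=1$ there is no other root in the interval $[\mu/2,\max|w|^{1/2}]$, since the right-hand side is $o(1)$ there. A double eigenvalue of Hill's equation would give a multiple root. So $E(\eta)=-\kappa(\eta)^2$ has the stated properties.

Next,
\[
P[n]=-\frac1{2\pi i}\oint_{|E+1|=1/2}g(n;E)\,dE .
\]
By (\ref{CT}), $\|P[n]\|\le Ce^{-\gamma|n|}$. By Lemma \ref{l-res}, $P[0]=p_*+o(1)$. This gives the assertion on $p(\eta)$. $\blacksquare$

\medskip
Put $z_0=e^{-\mu L}/a(\mu)$. This number is real, and
\begin{equation}\label{z0}
\log|z_0|=-\gamma/100+O(1).
\end{equation}
Let $z(\eta)$ and $\alpha(\eta)$ be the quantities of Lemma \ref{l-res} at the energy $\lambda-E(\eta)=-\mu^2+O(e^{-L/3})$. They are analytic in $\cA(\gamma/2)$, and there
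\begin{equation}\label{zeta}
z(\eta)=z_0(1+o(1)),\qquad \alpha(\eta)=\alpha_*(\mu)+o(1).
\end{equation}

\section{Approximation for the resolvent of $H_0$}\label{s5}

\subsection{Statement}

Let $A_*=\vartheta(\alpha_*(\mu)\otimes p_*)\vartheta$. In the next proposition the first term of (\ref{Kj}) comes from the horizontal wires and the second from the vertical wires.

\begin{proposition}\label{pr-res}
The functions $\hK(j;\sigma)$ are analytic in $\cA(\gamma/8)$. There exist a scalar function $\omega(\sigma)$ and an operator function $A(\sigma)$, analytic in $\cA(\gamma/8)$, such that in this annulus
\begin{gather}
\hK(0;\sigma)=K_*+o(1),\label{K0}\\
\hK(j;\sigma)=\omega(\sigma)^jA(\sigma)+\omega(1/\sigma)^jJA(1/\sigma)J+O(e^{-\gamma j/4}),\qquad j\ge1,\label{Kj}\\
\omega(\sigma)=z_0\sigma(1+o(1)),\qquad A(\sigma)=A_*+o(1).\label{omega}
\end{gather}
Moreover, $\omega(-\sigma)=-\omega(\sigma)$ and $\omega(\bar\sigma)=\overline{\omega(\sigma)}$.
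\end{proposition}

We shall use the following elementary fact twice.

\begin{lemma}\label{l-inv}
Let $s\ge3$ and $c\ne0$; both may depend on $L$. Let $f(\zeta)=c\zeta(1+o(1))$ be analytic in $\cA(s)$. Then in $\cA(s-1)$ the function $f$ is injective and $\zeta f'(\zeta)/f(\zeta)=1+o(1)$. The inverse function is defined on $c\,\cA(s-2)$ and has the form $c^{-1}\zeta(1+o(1))$.
\end{lemma}

\textbf{Proof.} In the variable $\tau=\log\zeta$ the map is $\tau\mapsto\tau+\log c+\epsilon(\tau)$, where $\epsilon=o(1)$ is $2\pi i$-periodic. Cauchy's estimate gives $\epsilon'=o(1)$ in the strip $|\re\tau|\le s-1$. Hence the map is injective in this strip, and it can be inverted by contraction. It commutes with the shift by $2\pi i$, so these properties pass to the annulus. $\blacksquare$

\subsection{Proof of Proposition \ref{pr-res}}

\emph{Step 1. Splitting of the resolvent.} For real nonzero $s,s'$ with $s+s'\ne0$,
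\[
\frac1{2\pi}\int_\R\frac{d\tau}{(s-i\tau)(s'+i\tau)}=\frac{\operatorname{sgn}s+\operatorname{sgn}s'}{2(s+s')} .
\]
The operator $h-\lambda/2$ is negative on the range of $P$ and positive on the range of $P^\perp=I-P$. By the spectral theorem, $R=R_1+R_2+R_3$, where
\[
R_1=R(I\otimes P),\qquad R_2=R(P\otimes I)=JR_1J,
\]
\[
R_3=R(P^\perp\otimes P^\perp-P\otimes P)=\frac1{2\pi}\int_\R(h-\lambda/2-i\tau)^{-1}\otimes(h-\lambda/2+i\tau)^{-1}d\tau .
\]
By (\ref{CT}),
\begin{equation}\label{R3}
\|R_3[\bn]\|\le Ce^{-\gamma(|n_1|+|n_2|)} .
\end{equation}
The Floquet decomposition in $y_2$ gives
\begin{equation}\label{R1}
R_1[\bn]=\oint_{|\eta|=1}g(n_1;\lambda-E(\eta))\otimes p(\eta)\,\eta^{n_2}\frac{d\eta}{2\pi i\eta}.
\end{equation}
We move the contour to $|\eta|=e^{\pm\gamma/2}$ and use Lemma \ref{l-res} and (\ref{zeta}). This yields
\begin{equation}\label{R1est}
\|R_1[\bn]\|\le C|2z_0|^{|n_1|}e^{-\gamma|n_2|/2}\le Ce^{-\gamma|n_2|/2}.
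\end{equation}
The same bound holds for $R_2[\bn]$ with $n_1$ and $n_2$ interchanged. Hence each series (\ref{defK}) converges in a neighborhood of $\cA(\gamma/8)$.

\emph{Step 2. The case $j=0$.} By (\ref{R3}) and (\ref{R1est}), the terms of (\ref{defK}) with $\bn=(l,-l)$, $l\ne0$, have total norm at most $C\sum_{l\ne0}e^{-\gamma|l|/4}=o(1)$.

The splitting of Step 1 also holds for $(H_*-\lambda)^{-1}$, with $P$ replaced by the projection onto $\varphi$. By (\ref{R1}) and Lemmas \ref{l-res} and \ref{l-band}, $R_1[0]=g_*(-\mu^2)\otimes p_*+o(1)$, and similarly for $R_2[0]$. By Lemma \ref{l-res}, (\ref{CT}) and dominated convergence, $R_3[0]$ tends to its counterpart for $H_*$. Thus $R[0]=(H_*-\lambda)^{-1}[0]+o(1)$, which proves (\ref{K0}).

\emph{Step 3. The contribution of $R_1$ for $j\ge1$.} For all $\bn\in\Z^2$ put
\[
S[\bn]=\oint_{|\eta|=1}z(\eta)^{n_1}\,\alpha(\eta)\otimes p(\eta)\,\eta^{n_2}\frac{d\eta}{2\pi i\eta}.
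\]
Then $S[\bn]=R_1[\bn]$ for $n_1\ge1$. For $\bn=(-l,j+l)$ with $l\ge0$, both $\|S[\bn]\|$ and $\|R_1[\bn]\|$ are at most $C|2/z_0|^le^{-\gamma(j+l)/2}$, while $|\sigma|^{n_1-n_2}\le e^{\gamma(j+2l)/8}$. By (\ref{z0}), replacing $R_1[\bn]$ by $S[\bn]$ in the sum over $n_1+n_2=j$ causes an error $O(e^{-3\gamma j/8})$.

The new sum can be computed exactly. By (\ref{z0}), (\ref{zeta}) and Lemma \ref{l-inv}, the map $\xi=\eta/z(\eta)$ has an inverse $\eta(\xi)=z_0\xi(1+o(1))$, analytic in $\cA(\gamma/4)$. We deform the contour in $S[\bn]$ to the image of the circle $|\xi|=1$. Since $z(\eta)^{n_1}\eta^{n_2}=\eta^j\xi^{-n_1}$, we obtain
\[
S[\bn]=\oint_{|\xi|=1}\eta(\xi)^j\,\mathsf A(\xi)\,\xi^{-n_1}\frac{d\xi}{2\pi i\xi},\qquad
\mathsf A(\xi)=\frac{\xi\eta'(\xi)}{\eta(\xi)}\,\alpha(\eta(\xi))\otimes p(\eta(\xi)).
\]
For fixed $j$ these are the Laurent coefficients of $\eta(\xi)^j\mathsf A(\xi)$. As $n_1-n_2=2n_1-j$, it follows that
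\[
\sum_{n_1+n_2=j}\sigma^{n_1-n_2}S[\bn]=\sigma^{-j}\eta(\sigma^2)^j\,\mathsf A(\sigma^2),\qquad \sigma\in\cA(\gamma/8).
\]
We put $\omega(\sigma)=\eta(\sigma^2)/\sigma$ and $A(\sigma)=\vartheta\,\mathsf A(\sigma^2)\vartheta$. Then (\ref{omega}) holds and $\omega$ is odd. Since $z(\bar\eta)=\overline{z(\eta)}$, we also have $\omega(\bar\sigma)=\overline{\omega(\sigma)}$.

\emph{Step 4. The contributions of $R_2$ and $R_3$.} We have $R_2[(n_1,n_2)]=JR_1[(n_2,n_1)]J$, and $\vartheta$ commutes with $J$. So $R_2$ gives the second term of (\ref{Kj}), with the same error as in Step 3. Finally, $|n_1|+|n_2|\ge(|j|+|n_1-n_2|)/2$ when $n_1+n_2=j$. By (\ref{R3}), the contribution of $R_3$ is $O(e^{-\gamma j/2})$. $\blacksquare$

\section{Preliminary estimates}\label{s6}

\subsection{The domain $\cD$ and the Wiener norm}

We put
\[
\cD=\{\sigma\in\cA(\gamma/8):|\omega(\sigma)|\le\varrho,\ |\omega(1/\sigma)|\le\varrho\},\qquad
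\Gamma=\{\sigma\in\cA(\gamma/8):|\omega(\sigma)|=\varrho\}.
\]
By (\ref{z0}) and (\ref{omega}), the set $\cD$ is compact, lies in $\cA(\gamma/50)$, and contains the unit circle and $\Gamma$. Its boundary lies in the union of $\Gamma$ and the image of $\Gamma$ under $\sigma\mapsto1/\sigma$.

By Lemma \ref{l-inv} we may use $\omega=\omega(\sigma)$ as a coordinate on the region
\begin{equation}\label{ring}
\varrho/2\le|\omega|\le2\varrho .
\end{equation}
In this region $|\omega(1/\sigma)|=O(z_0^2)=o(1)$. In particular, the part of it where $|\omega|<\varrho$ lies in the interior of $\cD$.

For a scalar, vector or operator function $f=\sum_{l\in\Z}f_l\omega^l$ on $\Gamma$ we put
\[
\|f\|_\cW=\sum_{l\in\Z}\|f_l\|\varrho^l .
\]
This norm is submultiplicative. If $f$ is analytic in (\ref{ring}), Cauchy's estimates give $\|f\|_\cW\le3\sup\|f\|$, the supremum being taken over (\ref{ring}). Therefore Proposition \ref{pr-res} and the first identity in (\ref{sym}) imply
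\begin{equation}\label{KW}
\|\hK(j)-\omega^jA_*\|_\cW+\|\hK(-j)-\omega^jJA_*^\top J\|_\cW=o(1)\varrho^j,\qquad j\ge1 .
\end{equation}
They also imply
\begin{equation}\label{Kbound}
\|\hK(j)\|_\cW+\sup_\cD\|\hK(j)\|\le C\varrho^{|j|},\qquad j\in\Z .
\end{equation}

The next lemma explains why one sequence of parameters is enough to flatten the band.

\begin{lemma}\label{l-uniq}
Let a scalar function $F$ be continuous on $\cD$ and analytic in its interior, and let $F(1/\sigma)=F(\sigma)$. If the coefficients $F_l$ of its expansion on $\Gamma$ vanish for all $l\ge0$, then $F=0$ on $\cD$.
\end{lemma}

\textbf{Proof.} Let $m=\max_\Gamma|F|$. By the symmetry and the maximum principle, $|F|\le m$ on $\cD$, and in particular for $|\omega|=\varrho/2$. As a function of $\omega$, $F$ extends analytically to $|\omega|>\varrho/2$ and vanishes at infinity. The Schwarz lemma gives $m\le m/2$. Hence $m=0$. $\blacksquare$

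\subsection{Removal of the impurity eigenvalue}

Let $\Theta=I-\langle\chi,\cdot\rangle\chi$. By Lemma \ref{l-bump} the operator $I-K_*\Theta$ is invertible: it fixes $\chi$ and acts as $I-K_*$ on the orthogonal complement of $\chi$. The operator $N_*=\Theta(I-K_*\Theta)^{-1}$ is symmetric, and $N_*\chi=0$. By (\ref{K0}), the function
\[
N(\sigma)=\Theta\bigl(I-\hK(0;\sigma)\Theta\bigr)^{-1}
\]
is analytic in $\cA(\gamma/8)$ and equals $N_*+o(1)$ there. By (\ref{sym}), $N(\sigma)^\top=N(1/\sigma)$. We put
\[
\cG_{jl}=\hK(j-l)+\hK(j)N\hK(-l),\qquad j,l\ge0 .
\]

\begin{lemma}\label{l-G}
There is a constant $C_1$ such that
\begin{equation}\label{Gbound}
\|\cG_{jl}\|_\cW+\sup_\cD\|\cG_{jl}\|\le C_1\varrho^{j+l},\qquad j,l\ge0 .
\end{equation}
There is a number $\beta>0$, independent of $L$, such that in the norm $\|\cdot\|_\cW$
\begin{gather}
\langle\chi,\cG_{00}\chi\rangle=1+o(1),\qquad \langle\chi,\cG_{00}\cG_{00}\chi\rangle=1+o(1),\label{lin0}\\
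\langle\chi,\cG_{0j}\cG_{j0}\chi\rangle=\beta\omega^{2j}+o(1)\varrho^{2j},\qquad j\ge1.\label{linj}
\end{gather}
\end{lemma}

\textbf{Proof.} Estimate (\ref{Gbound}) follows from (\ref{Kbound}). We have
\[
\cG_{j0}=\hK(j)(I+N\hK(0)),\qquad \cG_{0j}=(I+\hK(0)N)\hK(-j).
\]
Since $K_*\chi=\chi$ and $N_*\chi=0$,
\[
(I+N\hK(0))\chi=\chi+o(1),\qquad (I+\hK(0)N)^\top\chi=\chi+o(1).
\]
Together with (\ref{K0}) this gives (\ref{lin0}). Together with (\ref{KW}) and $J\chi=\chi$ it gives (\ref{linj}), with
\[
\beta=\langle\chi,JA_*^\top JA_*\chi\rangle=\langle A_*\chi,JA_*\chi\rangle .
\]
Explicitly,
\[
(A_*\chi)(\by)=\frac{\vartheta(\by)f_+(y_1,\mu)\varphi(y_2)}{2\mu a(\mu)}\int_{\mathcal B}f_-(y_1',\mu)\varphi(y_2')\vartheta(\by')\chi(\by')\,d\by' .
\]
By Lemma \ref{l-bump} this function is real, does not vanish in $\mathcal B$, and has constant sign. Hence $\beta>0$. $\blacksquare$

\section{Proof of Proposition \ref{pr-main}}\label{s7}

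\subsection{The scalar equation}

Let $\sigma\in\cD$ and $C_1\|t\|\le1/2$. The system (\ref{sys}) can be written as
\[
u_j=\hK(j)\Theta u_0+\sum_{l\ge0}\hK(j-l)v_l,\qquad v_l=t_lu_l+\delta_{l0}\langle\chi,u_0\rangle\chi .
\]
The equation with $j=0$ gives $\Theta u_0=N\sum_l\hK(-l)v_l$, and so $u_j=\sum_l\cG_{jl}v_l$. Conversely, the last relation with $j=0$ gives the same formula for $\Theta u_0$, because $\Theta(I+\hK(0)N)=N$. Thus (\ref{sys}) is equivalent to
\begin{equation}\label{sys2}
u_j=\sum_{l\ge0}\cG_{jl}t_lu_l+\langle\chi,u_0\rangle\,\cG_{j0}\chi .
\end{equation}

By (\ref{Gbound}), the sum on the right defines an operator in $\mathfrak X$ of norm at most $C_1\|t\|\le1/2$. So the equation
\[
u_j^\circ=\sum_l\cG_{jl}t_lu_l^\circ+\cG_{j0}\chi
\]
has a unique solution $u^\circ\in\mathfrak X$, and every solution of (\ref{sys2}) is a multiple of $u^\circ$. Put
\[
F(\sigma;t)=\langle\chi,u^\circ_0\rangle-1 .
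\]
If $F(\sigma;t)=0$, then $u^\circ$ is a nonzero solution of (\ref{sys2}), and the space of solutions is one-dimensional. \emph{It therefore suffices to find a small $t$ such that $F(\cdot\,;t)=0$ on $\cD$.}

\subsection{Properties of the function $F$}

The Neumann series gives
\begin{equation}\label{F}
F=\langle\chi,\cG_{00}\chi\rangle-1+\sum_{m\ge1}\ \sum_{j_1,\dots,j_m\ge0}t_{j_1}\cdots t_{j_m}\langle\chi,\cG_{0j_1}\cG_{j_1j_2}\cdots\cG_{j_m0}\chi\rangle .
\end{equation}
By (\ref{Gbound}), the term of degree $m$ is a bounded $m$-linear form on $\mathfrak T$ of norm at most $C_1^{m+1}$. This holds both for the norm $\|\cdot\|_\cW$ and for the supremum norm on $\cD$. In particular, $F$ is continuous on $\cD$, analytic in its interior, and $\|F\|_\cW<\infty$.

By (\ref{sym}),
\[
\cG_{jl}(\sigma)^\top=\cG_{lj}(1/\sigma),\qquad \cG_{jl}(-\sigma)=(-1)^{j-l}\cG_{jl}(\sigma),\qquad \overline{\cG_{jl}(\sigma)}=\cG_{jl}(\bar\sigma).
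\]
Inserting these identities in (\ref{F}), and reversing the order of the indices $j_1,\dots,j_m$ for the first one, we get
\[
F(1/\sigma;t)=F(\sigma;t),\qquad F(-\sigma;t)=F(\sigma;t),\qquad F(\bar\sigma;t)=\overline{F(\sigma;t)} .
\]
Recall that $\omega(\sigma)$ is odd and commutes with conjugation. Hence the coefficients $F_l(t)$ of the expansion of $F$ on $\Gamma$ are real, and they vanish for odd $l$. By Lemma \ref{l-uniq}, it remains to solve the equations
\begin{equation}\label{eqs}
F_{2j}(t)=0,\qquad j=0,1,2,\dots
\end{equation}

\subsection{The contraction}

Define $\Phi(t)=(F_0(t),\ \beta^{-1}F_2(t),\ \beta^{-1}F_4(t),\dots)$. Then $\Phi(t)\in\mathfrak T$, and the passage from $F$ to $\Phi$ is a linear map of norm at most $\max\{1,\beta^{-1}\}$. By (\ref{lin0}) and (\ref{linj}), the constant term of (\ref{F}) is $o(1)$ in the norm $\|\cdot\|_\cW$, and the linear term is
\[
t_0+\beta\sum_{j\ge1}t_j\omega^{2j}+o(1)\|t\| .
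\]
Therefore
\[
\Phi(t)=\Phi(0)+t+\mathcal Lt+\mathcal N(t),
\]
where $\|\Phi(0)\|=o(1)$, and $\mathcal L$ is a linear operator in $\mathfrak T$ with $\|\mathcal L\|=o(1)$. The map $\mathcal N$ collects the terms with $m\ge2$. So $\mathcal N(0)=0$, and on the ball $\|t\|\le\delta\le(2C_1)^{-1}$ the Lipschitz constant of $\mathcal N$ is at most $C_2\delta$, with $C_2$ independent of $L$.

We fix $\delta$ so that $C_2\delta\le1/4$. Then we take $L$ so large that $\|\mathcal L\|\le1/4$ and $\|\Phi(0)\|\le\delta/2$. The map $t\mapsto t-\Phi(t)$ now sends the ball $\|t\|\le\delta$ into itself and is a contraction with constant $1/2$. Its fixed point solves (\ref{eqs}) and satisfies $\|t\|\le2\|\Phi(0)\|=o(1)$.

This proves Proposition \ref{pr-main}. Theorem \ref{th-fib} and Theorem \ref{th1} follow by Section \ref{s3}. $\blacksquare$

\section{Application to the acoustic operator}\label{s8}

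The equation $-\operatorname{div}g\nabla u=Qu$ with positive $g$ and $Q$ describes time-harmonic acoustic waves. It also describes TM-polarized waves in a two-dimensional photonic crystal with permittivity $Q$ and permeability $1/g$. We pass to it by the ground state factorization, as is done in \cite{BS,BCS}.

\begin{theorem}\label{th-ac}
For every $\nu>0$ there exist smooth functions $g$, $Q_0$, $Q$ on $\R^2$, lying between two positive constants, with the following properties. The functions $g$ and $Q_0$ are $\Z^2$-periodic, $Q$ is $1$-periodic in $x_1$, and $|Q-Q_0|\le Ce^{-\nu|x_2|}$. The point $1$ lies in a spectral gap of the operator $-Q_0^{-1}\operatorname{div}g\nabla$ in $L_2(\R^2;Q_0)$. It is an eigenvalue of infinite multiplicity of the operator $-Q^{-1}\operatorname{div}g\nabla$ in $L_2(\R^2;Q)$.
\end{theorem}

\textbf{Proof.} In the setting of Theorem \ref{th1}, let $\lambda_0=\inf\spec\cH_0$, and let $\phi$ be the positive periodic solution of $\cH_0\phi=\lambda_0\phi$. Put
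\[
g=\phi^2,\qquad Q_0=(\lambda_*-\lambda_0)\phi^2,\qquad Q=(\lambda_*-\lambda_0-U)\phi^2 .
\]
By property $2^\circ$, the function $Q$ is bounded below by a positive constant. We have $\phi(\cH_0-\lambda_0)\phi=-\operatorname{div}g\nabla$. Hence the periodic operator is unitarily equivalent to $(\cH_0-\lambda_0)/(\lambda_*-\lambda_0)$, and $1$ lies in a gap of its spectrum. Moreover,
\[
\phi(\cH-\lambda_*)\phi=-\operatorname{div}g\nabla-Q .
\]
So division by $\phi$ maps $\operatorname{Ker}(\cH-\lambda_*)$ onto the required eigenspace. $\blacksquare$

\section{The magnetic operator. Proof of Theorem \ref{th2}}\label{s9}

The notation of this section is independent of that in Sections \ref{s3}--\ref{s8}. Put $\Lambda=(2n+1)b$.

\subsection{Construction of the field}

For functions $v_0,\dots,v_{n-1}$ of $s\in\R$ put $Q_j=e^{v_j}$ and $Q_n=0$. Consider the system
\begin{equation}\label{toda}
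v_0''=2\Lambda-3Q_0+Q_1,\qquad v_j''=Q_{j-1}-2Q_j+Q_{j+1}\quad(1\le j\le n-1).
\end{equation}
It has the equilibrium $Q_j^*=2(n-j)b$.

Let $M$ be the tridiagonal $n\times n$ matrix with the diagonal $(3,2,\dots,2)$ and off-diagonal entries $-1$. It is positive definite. With $\mathbf e_0=(1,0,\dots,0)$, the system (\ref{toda}) reads
\[
M^{-1}v''=-\nabla\mathcal V(v),\qquad \mathcal V(v)=\sum_je^{v_j}-2\Lambda\,(M^{-1}\mathbf e_0)\cdot v ,
\]
so it is Hamiltonian. The squared frequencies of its linearization at the equilibrium are the eigenvalues of $M\operatorname{diag}(Q_j^*)$. This matrix is similar to a positive definite Jacobi matrix, so its eigenvalues are positive and simple.

The Lyapunov center theorem \cite{SM} states that if all frequencies are nonzero, and one of them is simple and has no integer multiple among the others, then there are non-constant periodic solutions arbitrarily close to the equilibrium. It applies to the largest frequency. We take such a solution; it is real-analytic. Put
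\[
B=B_0=\Lambda-Q_0,\qquad B_{j+1}=(Q_j-Q_{j+1})/2\quad(0\le j\le n-1).
\]
At the equilibrium all $B_j$ equal $b$, so we may assume that $|B-b|<\delta$. If $B$ were constant, then (\ref{toda}) would show successively that all $Q_j$ are constant. Hence $B$ is not constant.

\subsection{Construction of the eigenfunctions}

The system (\ref{toda}) says that $v_j''=2(B_j-B_{j+1})$. Let $A_0=A$ be a primitive of $B$, and put $A_{j+1}=A_j-v_j'/2$. Then $A_j'=B_j$ for all $j$. For $k\in\R$ put
\[
X_j=\frac d{ds}+A_j-k,\qquad X_j^*=-\frac d{ds}+A_j-k .
\]
Direct differentiation gives
\begin{equation}\label{intertw}
X_jX_j^*=X_j^*X_j+2B_j,\qquad X_jQ_j^{-1/2}=Q_j^{-1/2}X_{j+1},\qquad X_j^*Q_j^{1/2}=Q_j^{1/2}X_{j+1}^*,
\end{equation}
the last two identities being valid for $j<n$.

The Fourier transform in $x_1$ decomposes $\cH_B$ into the direct integral of the operators
\[
h(k)=-\frac{d^2}{ds^2}+(A-k)^2=X_0^*X_0+B,\qquad k\in\R .
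\]
Thus $h(k)-\Lambda=X_0^*X_0-Q_0$. Define
\[
\psi_n(s)=\exp\Bigl(-\int_0^s(A_n(s')-k)\,ds'\Bigr),\qquad \psi_j=Q_j^{-1/2}X_{j+1}^*\psi_{j+1}\quad(j=n-1,\dots,0).
\]
The function $B_n=Q_{n-1}/2$ is bounded below by a positive constant, so $\psi_n$ has Gaussian decay. Consequently all $\psi_j$ belong to the Schwartz class.

We claim that $\psi_j\ne0$ and $X_j^*X_j\psi_j=Q_j\psi_j$. For $j=n$ this holds because $X_n\psi_n=0$ and $Q_n=0$. Suppose that it holds for $j+1$. By (\ref{intertw}),
\[
X_j\psi_j=Q_j^{-1/2}X_{j+1}X_{j+1}^*\psi_{j+1}=Q_j^{-1/2}(Q_{j+1}+2B_{j+1})\psi_{j+1}=Q_j^{1/2}\psi_{j+1}.
\]
Hence $\psi_j\neq0$, and $X_j^*X_j\psi_j=Q_j^{1/2}X_{j+1}^*\psi_{j+1}=Q_j\psi_j$. This proves the claim.

For $j=0$ we obtain $h(k)\psi_0=\Lambda\psi_0$ for every $k\in\R$, with $\psi_0$ continuous in $k$. So $\Lambda$ is an eigenvalue of $\cH_B$ of infinite multiplicity. $\blacksquare$

\section{Generalization to arbitrary dimension}\label{s10}

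Let $d=d_1+d_2$, and write $\bx=(\bx',\bx'')$ with $\bx'\in\R^{d_1}$ and $\bx''\in\R^{d_2}$.

\begin{theorem}
Let $1\le d_1\le d_2$. There exists a bounded real function $V\in C^\infty(\R^d)$, periodic in $\bx'$ with respect to $\Z^{d_1}$, such that the operator $-\Delta+V$ in $L_2(\R^d)$ has an eigenvalue of infinite multiplicity with an exponentially decaying eigenfunction.
\end{theorem}

\textbf{Proof.} With $V_0$, $U$, $\lambda_*$ and $\psi$ from Theorem \ref{th1}, put
\[
V(\bx)=\sum_{i=1}^{d_1}(V_0+U)(x_i',x_i'')+\sum_{i=d_1+1}^{d_2}w(x_i'').
\]
The product $\prod_{i\le d_1}\psi(x_i',x_i'')\prod_{i>d_1}\varphi(x_i'')$ is an eigenfunction with the eigenvalue $d_1\lambda_*-(d_2-d_1)$. Its first factor may be replaced by any element of the infinite-dimensional space $\operatorname{Ker}(\cH-\lambda_*)$. $\blacksquare$

\medskip
For $d_1=d$ there are no eigenvalues, by the theorem of Thomas. We do not know the answer when $d/2<d_1<d$.

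\end{document}
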